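\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Spectral Shift Function of a Convex Obstacle]{The Spectral Shift Function of an Arbitrary Convex Obstacle: Two-Term Weyl Asymptotics with an Almost Sharp Remainder}
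\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^n$, $n\geq2$, be a convex body with inradius $r$, let $H$ be the Dirichlet Laplacian in $L^2(\R^n\backslash K)$, and let $H_0=-\Delta$ in $L^2(\R^n)$. We prove that the spectral shift function of the pair $(H,H_0)$, that is, the scattering phase of $K$, satisfies
\[
\Big|\xi(k^2;H,H_0)-c_n|K|k^n-\tfrac14c_{n-1}|\partial K|k^{n-1}\Big|
\leq C|\partial K|k^{n-1}(kr)^{-1+\eps},\quad kr\geq1,
\]
for every $\eps>0$. Here $c_n$ is the Weyl constant and $C$ depends only on $n$ and $\eps$. Neither smoothness nor strict convexity is assumed. Thus, the two-term formula obtained by Majda and Ralston for smooth, strictly convex obstacles holds for all convex bodies, with a remainder $O(k^{n-2+\eps})$. Apart from $\eps$, this order is best possible already for a ball. As a consequence, the scattering phase obeys a P\'olya-type inequality as soon as $kr$ exceeds a constant depending only on $n$.
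\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}\label{s1}

This paper is concerned with Weyl's law in obstacle scattering in the absence of smoothness. Our aim is to show that the classical two-term formula for the scattering phase holds for every convex body, and that its remainder is essentially as small as it is for a ball. No parametrix for the reflected wave is available in this generality, so most of the paper is spent on estimates of the spectral function which use convexity alone.

To describe the problem, let $n\geq2$, let $K\subset\R^n$ be compact and convex with nonempty interior, and put $\Omega=\R^n\backslash K$. We denote by $H$ the Dirichlet Laplacian in $L^2(\Omega)$ and by $H_0=-\Delta$ the free Laplacian in $L^2(\R^n)$. Functions on $\Omega$ and bounded operators in $L^2(\Omega)$ are always extended by zero. The difference $e^{-H}-e^{-H_0}$ is of trace class (see, e.g., \cite{JK78}, \cite{St94}). By Krein's theorem (cf.\ \cite[Ch.~8]{Ya92}), $f(H)-f(H_0)$ is then of trace class for $f\in C_0^\infty(\R)$, and there is a unique $\xi=\xi(\,\cdot\,;H,H_0)\in L^1_{\rm loc}(\R)$, vanishing on $(-\infty,0)$, such that
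\begin{equation}\label{1.1}
\tr(f(H)-f(H_0))=\int_{\R}d\lambda\,\xi(\lambda)f'(\lambda),\quad f\in C_0^\infty(\R).
\end{equation}
We use the representative of $\xi$ which is continuous on $(0,\infty)$ (cf.\ Theorem \ref{t5.1}). It is called the scattering phase because the scattering matrix satisfies the Birman--Krein formula $\det S(\lambda)=e^{-2\pi i\xi(\lambda)}$.

Let $c_m$ be $(2\pi)^{-m}$ times the volume of the unit ball in $\R^m$. The exterior counterpart of Weyl's two-term conjecture reads
\begin{equation}\label{1.2}
\xi(k^2)\underset{k\to\infty}{=}c_n|K|k^n+\tfrac14c_{n-1}|\partial K|k^{n-1}+o\big(k^{n-1}\big).
\end{equation}
For obstacles with $C^\infty$ boundary it is well understood. Majda and Ralston \cite{MR78} treated strictly convex obstacles, and Petkov and Popov \cite{PP82} obtained a complete expansion for nontrapping ones. For arbitrary smooth obstacles, Melrose \cite{Me88} proved the leading term with remainder $O(k^{n-1})$, and Robert \cite{Ro96} obtained \eqref{1.2} if the periodic billiard trajectories have measure zero. We refer to \cite{GMWZ24} for further history and for numerical results which include obstacles with corners.

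Much less is known without smoothness. Jensen and Kato \cite{JK78} proved the leading term for star-shaped obstacles, using the monotonicity of $\xi$ and a Tauberian argument. Christiansen \cite{Ch98} compared $\xi$, for very general scatterers, with an eigenvalue counting function, up to an error of the size of the second term in \eqref{1.2}. For Lipschitz domains, second terms have been established for averaged quantities, namely heat traces \cite{Br93} and Riesz means \cite{FL20}. To the best of our knowledge, whether \eqref{1.2} holds for a general convex body has remained open. Such a body may have flat faces, a dense set of edges, and a purely singular curvature measure.

Our starting point is the representation
\begin{equation}\label{1.3}
\xi(\lambda)=\int_{\R^n}d^nx\,\big[c_n\lambda^{n/2}-e(\lambda;x)\big],
\end{equation}
where $e(\lambda;x)$ is the spectral function of $H$ on the diagonal and the integral is suitably regularized at infinity. By scaling we may take $\lambda=1$, so that the inradius $r$ of $K$ becomes the large parameter. In place of curvature we use the radius $\varrho(q)$ of the largest ball in $K$ touching $\partial K$ at $q$. Section \ref{s2} recalls that the mean of $\min\{1,1/\varrho\}$ over $\partial K$ is $O(r^{-1}\ln r)$.

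Section \ref{s3} contains a Morawetz estimate and a virial identity for the resolvent of $H$. The identity expresses the fact that $\Omega$ is almost invariant under dilations centered at $q$, the defect being proportional to $1/\varrho(q)$.

In Section \ref{s4} we analyze the integrand in \eqref{1.3} at distance $d\gg1$ from $K$ by means of wave packets. By convexity, a packet never meets $K$ in at least one of the two time directions, unless it is glancing within an angle of about $1/d$. One time direction suffices to determine its spectral measure, so only glancing packets contribute. Iterating the virial identity shows that they contribute about $\min\{1/\varrho,d^{-2}\}$ per unit of surface area and per dyadic range of $d$.

Section \ref{s5} justifies \eqref{1.3}. Section \ref{s6} treats the points close to $\partial K$ by comparison with a half-space, which produces the second term in \eqref{1.2}. These results are combined in Section \ref{s7} to yield our principal result.

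\begin{theorem}\label{t1.1}
Let $n\geq2$ and $\eps>0$. There exists $C_{n,\eps}\in(0,\infty)$ such that for every compact convex set $K\subset\R^n$ with inradius $r>0$, and every $k\geq1/r$,
\begin{equation}\label{1.4}
\Big|\xi(k^2;H,H_0)-c_n|K|k^n-\tfrac14c_{n-1}|\partial K|k^{n-1}\Big|
\leq C_{n,\eps}|\partial K|k^{n-1}(kr)^{-1+\eps}.
\end{equation}
In particular, \eqref{1.2} holds for every convex body, with remainder $O(k^{n-2+\eps})$.
\end{theorem}

For smooth, strictly convex $K$, the third term in the expansion of $\xi(k^2)$ is a nonzero multiple of $k^{n-2}$ times the integral of the mean curvature (cf.\ \cite{MR78}, \cite{PP82}). Hence the exponent $-1+\eps$ in \eqref{1.4} cannot be replaced by any number below $-1$.

The decomposition according to the distance from the boundary follows Seeley \cite{Se78}, and the form of the uniform remainder is modeled on the estimates for Riesz means in convex domains of Frank and Larson \cite{FL20}. Other borrowed tools are credited where they are used. Appendix \ref{sA} recalls Pleijel's inversion formula, and Appendix \ref{sB} lists our notation.

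\section{Some Background on Dirichlet Laplacians and Convex Bodies}\label{s2}

In this section we collect the standard facts needed later. The following assumption is in force throughout the paper.

\begin{hypothesis}\label{h2.1}
Let $n\geq2$, let $K\subset\R^n$ be compact and convex with inradius $r>0$, and put $\Omega=\R^n\backslash K$. The operator $H$ is associated with the form $\|\nabla u\|^2$ on $W_0^{1,2}(\Omega)$.
\end{hypothesis}

The heat kernel of the Dirichlet Laplacian on any open set lies between $0$ and the free heat kernel. Hence the spectral projection $E_H(\lambda)=E_H((-\infty,\lambda])$ has an integral kernel, and
\[
e(\lambda;x):=\int d^nx'\,|E_H(\lambda)(x,x')|^2\leq C\lambda^{n/2},\quad\lambda>0.
\]
We set $e(\lambda;x)=0$ for $x\in K$ and introduce
\begin{equation}\label{2.1}
D(\lambda;x)=c_n\lambda^{n/2}-e(\lambda;x),\quad\text{so that}\quad|D(\lambda;x)|\leq C\lambda^{n/2}.
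\end{equation}
For bounded, real-valued, compactly supported $\chi$ one has
\begin{equation}\label{2.2}
\int d^nx\,\chi(x)^2D(\lambda;x)=\tr\big(\chi[E_{H_0}(\lambda)-E_H(\lambda)]\chi\big).
\end{equation}
We abbreviate $P=E_H(1)$, $P_0=E_{H_0}(1)$, and $D=D(1;\,\cdot\,)$.

\begin{lemma}\label{l2.2}
Let $B$ be a ball of radius one and $s>0$. Then $\|1_BP\|_{\cB_s}\leq C_{n,s}$. The same holds for the Dirichlet Laplacian on any open subset of $\R^n$.
\end{lemma}
\begin{proof}
Let $x_0$ be the center of $B$ and $v(x)=e^{-|x-x_0|}$. By the heat kernel bound, $T_j=v^je^{-H}v^{1-j}$ has Hilbert--Schmidt norm at most $C_{n,j}$. Since
\[
1_BP=\big(1_Bv^{-N}\big)T_N\cdots T_1\big(e^{NH}P\big),
\]
H\"older's inequality for Schatten classes gives the claim for $s=2/N$, $N\in\N$.
\end{proof}

Next, let $d(x)=\dist(x,K)$, let $p(x)$ be the point of $K$ nearest to $x$, and let $\nu(q)$ be the outer unit normal of $K$, which is unique for a.e.\ $q\in\partial K$. We denote by $\varrho(q)\in[0,r]$ the largest radius of a closed ball in $K$ containing $q$, and put
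\[
\beta(q)=\min\{1,1/\varrho(q)\},\quad q\in\partial K.
\]
If $\varrho(q)>0$, the normal at $q$ is unique. Inequality \eqref{2.6} below is due to McMullen \cite{Mc74} and to Sch\"utt and Werner \cite{SW90}.

\begin{lemma}\label{l2.3}
Assume Hypothesis \ref{h2.1}. \\
$(i)$ If $0\in\partial K$, $\varrho=\varrho(0)>0$, and $\nu(0)=e_n$, then for a.e.\ $x\in\partial K$,
\begin{equation}\label{2.3}
(x+\varrho e_n)\cdot\nu(x)\geq\varrho,\qquad0\leq x\cdot\nu(x)\leq2|x|^2/\varrho.
\end{equation}
$(ii)$ If $r\geq2$, then
\begin{equation}\label{2.4}
\int_{\partial K}dS\,\beta\leq C|\partial K|r^{-1}\ln r.
\end{equation}
$(iii)$ If $0<t\leq r$ and $F$ is a Borel function with $|F|\leq1$, then
\begin{equation}\label{2.5}
\bigg|\int_{0<d(x)<t}d^nx\,F(x)-\int_{\partial K}dS(q)\int_0^tds\,F(q+s\nu(q))\bigg|\leq C|\partial K|\frac{t^2}{r}.
\end{equation}
\end{lemma}
\begin{proof}
$(i)$ The first inequality says that the ball $B(-\varrho e_n,\varrho)$ lies on the inner side of the supporting hyperplane at $x$. It is equivalent to $|\nu(x)-e_n|^2\leq2x\cdot\nu(x)/\varrho$. Since $0\in K$ and $x_n\leq0$, one also has $0\leq x\cdot\nu(x)\leq|x||\nu(x)-e_n|$. These two facts imply the last inequality in \eqref{2.3}.

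$(ii)$ For $0<s<r$, the convex set $K_s=\{x\,|\,B(x,s)\subset K\}$ contains a translate of $(1-s/r)K$. For each $x\in\partial K_s$ there is $q\in\partial K$ with $|x-q|=s$. Then $\varrho(q)\geq s$, and $x$ is the point of $K_s$ nearest to $q$. The nearest point map is $1$-Lipschitz, and surface area is monotone on convex bodies. Therefore,
\begin{equation}\label{2.6}
|\{q\in\partial K\,|\,\varrho(q)\geq s\}|\geq|\partial K_s|\geq(1-s/r)^{n-1}|\partial K|.
\end{equation}
Consequently, the left-hand side of \eqref{2.4} is at most $|\partial K|\int_0^1d\tau\,\min\{1,(n-1)/(\tau r)\}$.

$(iii)$ We may assume $0\leq F\leq1$. The $1$-Lipschitz map $p$ takes $\{d=s\}$ onto $\partial K$, and $q+s\nu(q)$ is the only preimage of $q$ if the normal at $q$ is unique. By the coarea formula, the difference in \eqref{2.5} is thus nonnegative. The same holds for $1-F$, so it suffices to consider $F=1$. Since $\{d\leq s\}$ is contained in a translate of $(1+s/r)K$, the area of $\{d=s\}$ is at most $(1+s/r)^{n-1}|\partial K|$, and \eqref{2.5} follows.
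\end{proof}

Finally, we recall the Rellich identity in the Lipschitz domain $\Omega$. If $u,v\in\dom(H)$, then $\partial_\nu u,\partial_\nu v\in L^2(\partial K)$, and for every real vector field $Z\in C_0^\infty(\R^n;\R^n)$ with Jacobian matrix $Z'$,
\begin{align}
&\int_\Omega d^nx\,\big[\ol{\Delta v}\,Z\cdot\nabla u+\ol{Z\cdot\nabla v}\,\Delta u\big]
+\int_{\partial K}dS\,(Z\cdot\nu)\,\ol{\partial_\nu v}\,\partial_\nu u\notag\\
&\quad=\int_\Omega d^nx\,\big[(\operatorname{div}Z)\,\ol{\nabla v}\cdot\nabla u-\ol{\nabla v}\cdot\big(Z'+Z'^{\top}\big)\nabla u\big].\label{2.7}
\end{align}
This is the classical identity combined with the regularity theorem of Ne\v{c}as (cf.\ \cite[Theorem~4.24]{Mc00}) and the density theorem of \cite{CD98}; see also \cite{CM08}. By a cutoff at infinity, \eqref{2.7} extends to bounded smooth $Z$ with bounded $Z'$. If $u$, $v$, and their gradients decay exponentially in the $L^2$ sense, boundedness of $Z'$ suffices.

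\section{A Morawetz Estimate and a Virial Identity for $(H-z)^{-1}$}\label{s3}

In this section we draw two consequences from \eqref{2.7}. The first is a variant of the estimates of Morawetz and Ludwig \cite{ML68} and of Perthame and Vega \cite{PV99} (cf.\ also \cite{CM08}). We include its proof because we need constants independent of $K$.

\begin{lemma}\label{l3.1}
Assume Hypothesis \ref{h2.1} and $0\in\partial K$. There exists $d_0=d_0(n)$ such that the following holds. Let $d\geq d_0$, let $f\in L^2(\Omega)$ be supported in $B=B(0,2d)$, let $z=\lambda+iy$ with $1/2\leq\lambda\leq2$ and $0<|y|\leq1$, and put $u=(H-z)^{-1}f$. Then
\begin{equation}\label{3.1}
\|u\|_{W^{1,2}(B)}\leq Cd\|f\|,
\end{equation}
and the same bound holds with $H$ replaced by $H_0$. If $\varrho=\varrho(0)\geq d$, then also
\begin{equation}\label{3.2}
\int_{\partial K\cap B(0,\varrho)}dS\,|\partial_\nu u|^2\leq Cd\|f\|^2.
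\end{equation}
\end{lemma}
\begin{proof}
Abbreviate $Q=\|f\|\|u\|_{W^{1,2}(B)}$. Testing the equation $-\Delta u=zu+f$ with $u$ gives $|y|\|u\|^2\leq Q$ and $\|\nabla u\|^2\leq2\|u\|^2+Q$. Hence $|y|\|u\|\|\nabla u\|\leq CQ$.

Let $W$ be real-valued and smooth, with derivatives of orders one to four bounded by $C$, and put $Mu=2\nabla W\cdot\nabla u+(\Delta W)u$. Then $(u,Mu)$ is purely imaginary and bounded by $C\|u\|\|\nabla u\|$. Using \eqref{2.7} with $Z=\nabla W$, one obtains
\begin{align}
&\int_\Omega d^nx\,\big[2\,\ol{\nabla u}\cdot W''\nabla u-\tfrac12(\Delta^2W)|u|^2\big]
+\int_{\partial K}dS\,(\partial_\nu W)|\partial_\nu u|^2\notag\\
&\quad=\Re(zu+f,Mu)\leq CQ.\label{3.3}
\end{align}
First take $W=W_1=(d^2+|x|^2)^{1/2}$, and put $m=d^2W_1^{-3}$. Then
\[
W_1''\geq mI_n,\quad|\Delta^2W_1|+|\Delta m|\leq Cd^{-2}m,\quad\partial_\nu W_1\geq0\text{ on }\partial K.
\]
Testing the equation with $mu$ yields
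\[
\lambda\int d^nx\,m|u|^2\leq\int d^nx\,\big[m|\nabla u|^2+\tfrac12|\Delta m||u|^2\big]+Q.
\]
For $d\geq d_0$, the terms carrying a factor $d^{-2}$ can be absorbed, and hence
\[
\int d^nx\,m\big[|u|^2+|\nabla u|^2\big]\leq CQ.
\]
Since $m\geq c/d$ on $B$, this proves \eqref{3.1} and $Q\leq Cd\|f\|^2$. The proof for $H_0$ is the same, without the boundary term.

If $\varrho\geq d$, apply \eqref{3.3} once more, with the convex function $W=(\varrho^2+|x+\varrho\nu(0)|^2)^{1/2}$. It satisfies $|\Delta^2W|\leq CW^{-3}\leq Cm$. By \eqref{2.3}, $\partial_\nu W\geq\varrho/W$ on $\partial K$, and $\varrho/W\geq1/3$ in $B(0,\varrho)$. This proves \eqref{3.2}.
\end{proof}

Next, we introduce the generator of dilations $A=x\cdot\nabla+n/2$ and write
\[
F_z(h,f)=\big(h,(H-z)^{-1}f\big),\quad F_z^0(h,f)=\big(h,(H_0-z)^{-1}f\big),\quad\Im(z)>0.
\]
Dilations are a classical tool for star-shaped obstacles (see, e.g., \cite{JK78}), where one exploits the sign of $x\cdot\nu$. Here we exploit its smallness.

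\begin{lemma}\label{l3.2}
Assume Hypothesis \ref{h2.1} and $0\in\partial K$, and let $f,h\in C_0^\infty(\Omega)$. \\
$(i)$ For $\Im(z)>0$, put $u=(H-z)^{-1}f$ and $v=(H-\ol z)^{-1}h$. Then
\begin{align}
&2z\,\partial_zF_z(h,f)+2F_z(h,f)+F_z(Ah,f)+F_z(h,Af)=-b_z(h,f),\label{3.4}\\
&b_z(h,f):=\int_{\partial K}dS\,(x\cdot\nu)\,\ol{\partial_\nu v}\,\partial_\nu u.\notag
\end{align}
In particular, $b_z(h,f)$ is analytic in $z$. The function $F_z^0$ satisfies \eqref{3.4} with right-hand side zero. \\
$(ii)$ Let $d\geq d_0$ and $4d\leq L\leq\varrho=\varrho(0)$, and let $f,h$ be supported in $B(0,2d)$. If $1/2\leq\Re(z)\leq2$ and $0<y=\Im(z)\leq1/d$, then
\begin{equation}\label{3.5}
|b_z(h,f)|\leq C\big[dL^2\varrho^{-1}+y^{-3}e^{-cyL}\big]\|h\|\|f\|.
\end{equation}
\end{lemma}
\begin{proof}
By the Combes--Thomas argument \cite{CT73}, $u$ and $v$ decay exponentially in $W^{1,2}$. Under the assumptions in $(ii)$, it gives
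\begin{equation}\label{3.6}
\big\|e^{cy|x|}u\big\|_{W^{1,2}(\Omega)}\leq Cy^{-1}\|f\|,
\end{equation}
and likewise for $v$. Indeed, the resolvent has norm at most $C/y$ from $W^{-1,2}(\Omega)$ to $W_0^{1,2}(\Omega)$, while conjugation by $e^{\vartheta}$, $|\nabla\vartheta|\leq cy$, changes the form of $H$ by one of norm at most $Ccy$.

$(i)$ Identity \eqref{2.7} with $Z=x$ is equivalent to
\[
(Hv,Au)+(Av,Hu)=2(v,Hu)+b_z(h,f).
\]
Insert $Hu=zu+f$ and $Hv=\ol zv+h$, and use $(v,Au)+(Av,u)=0$. This gives
\[
-(Ah,u)-(v,Af)=2z(v,u)+2(v,f)+b_z(h,f),
\]
which is \eqref{3.4} since $(v,u)=\partial_zF_z(h,f)$. For $H_0$ there is no boundary term.

$(ii)$ Since $x\cdot\nu\geq0$, it suffices, by the Cauchy--Schwarz inequality, to estimate the integral of $(x\cdot\nu)|\partial_\nu u|^2$ over $\partial K$; the function $v$ is treated in the same way. By \eqref{2.3} and \eqref{3.2}, the part where $|x|<L$ contributes at most $CdL^2\varrho^{-1}\|f\|^2$. For the rest, use \eqref{2.7} with $Z=\zeta(|x|/L)x$, where $\zeta\geq0$ is smooth, $\zeta=0$ on $[0,1/2]$, and $\zeta=1$ on $[1,\infty)$. Since $\Delta u=-zu$ where $Z\neq0$, this part is at most
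\[
C\int_{|x|\geq L/2}d^nx\,|x|\big[|u|^2+|\nabla u|^2\big]\leq Cy^{-3}e^{-cyL}\|f\|^2,
\]
by \eqref{3.6}, after decreasing $c$.
\end{proof}

\section{Analysis of the Spectral Function Away from $\partial K$}\label{s4}

In this section we estimate smooth local averages of $D$ at a large distance from $K$. From now on we fix $0<\eps\leq1/(10n)$. For $x_0\in\Omega$ we write
\begin{equation}\label{4.1}
d=d(x_0),\quad\sigma=d^{1-\eps},\quad\theta=d^{-1+2\eps},
\end{equation}
and we assume that $d\geq d_1$, with $d_1=d_1(n,\eps)$ sufficiently large. The origin is placed at $p(x_0)$.

\begin{definition}\label{d4.1}
$(i)$ A bump at $x_0$ is a function $\chi\in C_0^\infty(B(x_0,8\sigma))$ with $|\partial^\alpha\chi|\leq C_\alpha\sigma^{-|\alpha|}$ for all $\alpha$. \\
$(ii)$ A packet at $x_0$ with momentum $\eta\in\R^n$ is a function $g(x)=\sigma^{-n/2}\chi(x)e^{i\eta\cdot x}$, where $\chi$ is a bump at $x_0$. \\
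$(iii)$ A unit vector $\omega$ is called separating if $\omega\cdot(x_0-x)\geq d/2$ for all $x\in K$.
\end{definition}

Constants in this section may depend on the numbers $C_\alpha$. Packets belong to $C_0^\infty(\Omega\cap B(0,2d))$, and the vector $\omega_0=x_0/d$ is separating. By \eqref{3.1}, any two packets $g,h$ at $x_0$ satisfy
\begin{equation}\label{4.2}
|F_z(h,g)|+|F_z^0(h,g)|\leq Cd,\quad1/2\leq\Re(z)\leq2,\;0<\Im(z)\leq1.
\end{equation}
We begin with a propagation estimate of the type introduced by Enss \cite{En78}.

\begin{lemma}\label{l4.2}
Let $g,h$ be packets at $x_0$ with the same momentum $\eta$, $|\eta|\leq2$. Then for all $N\in\N$ and $\Im(z)\geq d^{-2+3\eps}$,
\begin{equation}\label{4.3}
|F_z(h,g)-F_z^0(h,g)|\leq C_Nd^{-N}[\Im(z)]^{-2}.
\end{equation}
If $|\eta\cdot\omega|\geq\theta$ for some separating $\omega$, then \eqref{4.3} holds for all $\Im(z)>0$.
\end{lemma}
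\begin{proof}
For the first assertion take $\omega=\omega_0$. Since $H$ and $H_0$ commute with complex conjugation, $F_z(h,g)=F_z(\ol g,\ol h)$, and likewise for $F_z^0$. Conjugation reverses $\eta$, so we may assume $\eta\cdot\omega\geq0$.

Put $u(t)=e^{-itH_0}g$. By Galilean invariance and scaling,
\begin{equation}\label{4.4}
\big\||x-x_0-2t\eta|^M\partial^\alpha u(t)\big\|\leq C_M(\sigma+t/\sigma)^M,\quad|\alpha|\leq1,\;t\geq0,\;M\in\N.
\end{equation}
On the half-space $U=\{x\,|\,\omega\cdot(x-x_0)\leq-d/4\}$ one has $|x-x_0-2t\eta|\geq d/4+2t\,\eta\cdot\omega$. Therefore,
\begin{equation}\label{4.5}
\|u(t)\|_{W^{1,2}(U)}\leq C_M\bigg(\frac{\sigma+t/\sigma}{d+t\,\eta\cdot\omega}\bigg)^M\leq C_Md^{-\eps M}.
\end{equation}
The last inequality holds for $0\leq t\leq\sigma^2$ in all cases, and for all $t\geq0$ if $\eta\cdot\omega\geq\theta$.

Choose a smooth function $\varphi$, with first and second derivatives bounded by $C$, which equals $1$ outside $U$ and vanishes near $K$. Then $\varphi u(t)\in\dom(H)$, $\varphi g=g$, and $\varphi h=h$. Duhamel's formula and \eqref{4.5} give
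\[
\big|\big(h,[e^{-itH}-e^{-itH_0}]g\big)\big|\leq\|h\|\int_0^tds\,\|[\Delta,\varphi]u(s)\|\leq C_Nd^{-N}t
\]
in the stated range of $t$. It remains to use $(H-z)^{-1}=i\int_0^\infty dt\,e^{izt}e^{-itH}$. In the first assertion, the times $t\geq\sigma^2$ contribute at most $Cy^{-1}e^{-y\sigma^2}$, $y=\Im(z)$. This is bounded by the right-hand side of \eqref{4.3} since $y\sigma^2\geq d^\eps$.
\end{proof}

Item $(iv)$ of the next lemma is the main step toward the remainder in \eqref{1.4}.

\begin{lemma}\label{l4.3}
Let $g$ be a packet at $x_0$ with momentum $\eta$, put $\delta=(g,[P_0-P]g)$ and $\varrho=\varrho(p(x_0))$, and let $N\in\N$. \\
$(i)$ If $|\eta|\neq1$, then $|\delta|\leq C_N(\sigma\,||\eta|-1|)^{-2N}$. \\
$(ii)$ If $|\eta|\leq2$ and $|\eta\cdot\omega|\geq\theta$ for some separating $\omega$, then $|\delta|\leq C_Nd^{-N}$. \\
$(iii)$ If $|\eta|\leq2$, then $|\delta|\leq Cd^{-1+3\eps}$. \\
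$(iv)$ If $|\eta|\leq2$ and $d^2\leq\varrho\leq(2d)^{1/\eps}$, then $|\delta|\leq Cd^{1+3\eps}/\varrho$.
\end{lemma}
\begin{proof}
$(i)$ Since $g\in C_0^\infty(\Omega)$,
\[
\big\|(H-|\eta|^2)^Ng\big\|=\big\|(H_0-|\eta|^2)^Ng\big\|\leq C_N[(1+|\eta|)/\sigma]^N.
\]
By the spectral theorem, the asserted bound holds for $\|Pg\|^2$ and $\|P_0g\|^2$ if $|\eta|>1$, and for $\|g-Pg\|^2$ and $\|g-P_0g\|^2$ if $|\eta|<1$.

For the remaining items put $\Phi(z)=F_z(g,g)-F_z^0(g,g)$. The spectral measures of $g$ with respect to $H$ and $H_0$ have the same total mass. Hence Lemma \ref{lA.1} and \eqref{4.2} imply
\begin{equation}\label{4.6}
|\delta|\leq Cdy_0+\int_{y_0}^\infty dy\,|\Phi(1+iy)|,\quad0<y_0\leq1.
\end{equation}
Items $(ii)$ and $(iii)$ follow from Lemma \ref{l4.2} upon choosing $y_0=d^{-N-1}$ and $y_0=d^{-2+3\eps}$, respectively.

$(iv)$ Put $y_0=2d^\eps/\varrho$ and $y_1=d^{-3/2}$, so that $y_0<y_1$. The upper bound on $\varrho$ ensures that every $O(d^{-\infty})$ term is also $O(\varrho^{-\infty})$. Since $|x|\leq2d$ on $\supp(g)$, the functions $g_j=d^{-j}A^jg$, $j\geq0$, are again packets at $x_0$. Set
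\[
\Phi_{j,l}(z)=F_z(g_j,g_l)-F_z^0(g_j,g_l),\quad b_{j,l}(z)=b_z(g_j,g_l).
\]
By Lemma \ref{l3.2}\,$(i)$,
\begin{equation}\label{4.7}
\Phi_{j,l}'=-(2z)^{-1}\big[2\Phi_{j,l}+d\,\Phi_{j+1,l}+d\,\Phi_{j,l+1}+b_{j,l}\big].
\end{equation}
Let $y\in[y_0,y_1]$ and $L=d^\eps/y$, so that $4d\leq L\leq\varrho$. On the disc $|z-1-iy|\leq y/2$, estimate \eqref{3.5} yields
\[
|b_{j,l}(z)|\leq C_{j,l}\big[d^{1+2\eps}\varrho^{-1}y^{-2}+\varrho^3e^{-cd^\eps}\big]\leq C_{j,l}\,d^{1+2\eps}\varrho^{-1}y^{-2}.
\]
By Cauchy's estimates,
\begin{equation}\label{4.8}
\big|b_{j,l}^{(m)}(1+iy)\big|\leq C_{j,l,m}\,d^{1+2\eps}\varrho^{-1}y^{-2-m},\quad m\geq0.
\end{equation}
Iterating \eqref{4.7} expresses $\Phi^{(N)}$ as a finite linear combination of functions $\Phi_{j,l}$, with coefficients $O(d^N)$, and of functions $b_{j,l}^{(m)}$, $0\leq m\leq N-1$, with coefficients $O(d^{N-1-m})$. Since $d\leq1/y$, \eqref{4.2} and \eqref{4.8} give
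\begin{equation}\label{4.9}
\big|\Phi^{(N)}(1+iy)\big|\leq C_N\big[d^{N+1}+d^{1+2\eps}\varrho^{-1}y^{-N-1}\big],\quad y_0\leq y\leq y_1.
\end{equation}
On the other hand, $y_1/2\geq d^{-2+3\eps}$. By Lemma \ref{l4.2} and Cauchy's estimates, $\Phi$ and each of its derivatives at $1+iy_1$ are $O(d^{-\infty})$. Taylor's formula at that point and \eqref{4.9} imply, for $y_0\leq y\leq y_1$,
\begin{align*}
|\Phi(1+iy)|&\leq O(d^{-\infty})+\int_y^{y_1}ds\,s^{N-1}\big|\Phi^{(N)}(1+is)\big|\\
&\leq C_N\big[d^{1-N/2}+d^{1+2\eps}\varrho^{-1}y^{-1}\big].
\end{align*}
Choose $N\geq2+2/\eps$, so that $d^{1-N/2}\leq C/\varrho$. Inserting this bound in \eqref{4.6}, and using Lemma \ref{l4.2} for $y\geq y_1$, one obtains
\[
|\delta|\leq Cd^{1+2\eps}\varrho^{-1}\ln\varrho\leq Cd^{1+3\eps}/\varrho.\qedhere
\]
\end{proof}

Integrating over the momentum yields the principal result of this section.

\begin{theorem}\label{t4.4}
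Let $a$ be a real-valued bump at $x_0$, supported in $B(x_0,4\sigma)$. \\
$(i)$ Suppose that $K$ has width at most $2d$ in each of $\ell$ mutually orthogonal directions, $0\leq\ell\leq n$. Then
\begin{equation}\label{4.10}
\bigg|\int d^nx\,aD\bigg|\leq C\sigma^n\theta^{1+\max\{\ell,1\}}d^{-1+3\eps}.
\end{equation}
If $\ell=n$, the left-hand side is $O(d^{-\infty})$. \\
$(ii)$ If $r\leq(2d)^{1/\eps}$, then
\begin{equation}\label{4.11}
\bigg|\int d^nx\,aD\bigg|\leq C\sigma^nd^{-1+7\eps}\min\big\{\beta(p(x_0)),d^{-2}\big\}.
\end{equation}
\end{theorem}
\begin{proof}
If $\widetilde a$ is a real-valued bump equal to $1$ on $\supp(a)$, then $4a=(a+\widetilde a)^2-(a-\widetilde a)^2$. It therefore suffices to treat $\chi^2$ in place of $a$, with $\chi$ a real-valued bump. Let $\delta(\eta)$ be the quantity in Lemma \ref{l4.3} for $g=\sigma^{-n/2}\chi e^{i\eta\cdot x}$. By \eqref{2.2} and Plancherel's theorem, applied to the kernels of $P\chi$ and $P_0\chi$,
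\begin{equation}\label{4.12}
\int d^nx\,\chi^2D=(2\pi)^{-n}\sigma^n\int_{\R^n}d^n\eta\,\delta(\eta).
\end{equation}
By Lemma \ref{l4.3}\,$(i),(ii)$, up to an error $O(d^{-\infty})$, the integration may be restricted to
\[
\Sigma=\big\{\eta\,\big|\,||\eta|-1|\leq\theta\text{ and }|\eta\cdot\omega|\leq\theta\text{ for all separating }\omega\big\}.
\]
Using only $\omega_0$, one finds $|\Sigma|\leq C\theta^2$. Now suppose that $K$ has width at most $2d$ in the direction of a unit vector $\tau$. Then $|\tau\cdot(x_0-x)|\leq3d$ for $x\in K$, and hence $(\omega_0+\tau/8)\cdot(x_0-x)\geq5d/8$. Thus the unit vector in the direction of $\omega_0+\tau/8$ is separating, which implies $|\eta\cdot\tau|\leq17\theta$ on $\Sigma$. It follows that $|\Sigma|\leq C\theta^{1+\ell}$ if $1\leq\ell\leq n-1$, and that $\Sigma=\emptyset$ if $\ell=n$.

Item $(i)$ now follows from Lemma \ref{l4.3}\,$(iii)$. Under the assumption in $(ii)$, Lemma \ref{l4.3}\,$(iii),(iv)$ give $|\delta(\eta)|\leq Cd^{1+3\eps}\min\{\beta(p(x_0)),d^{-2}\}$ on $\Sigma$. The minimum is at least $(2d)^{-1/\eps}$, so the error $O(d^{-\infty})$ can be absorbed, and \eqref{4.11} follows.
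\end{proof}

\section{Representing $\xi(\,\cdot\,;H,H_0)$ in Terms of the Spectral Function}\label{s5}

In this section we make \eqref{1.3} precise. Identities of this kind are known as Friedel sum rules; see \cite{KKN13} for potential scattering. Fix $\psi\in C_0^\infty(B(0,2))$ with $0\leq\psi\leq1$ and $\psi=1$ on $B(0,1)$. Choose $L_0$ with $K\subset B(0,L_0/4)$, and put $L_m=2^mL_0$ and $\psi_m(x)=\psi(x/L_m)$.

\begin{theorem}\label{t5.1}
Assume Hypothesis \ref{h2.1}. Then $\xi$ has a representative which is continuous on $(0,\infty)$, and it is given by
\begin{equation}\label{5.1}
\xi(\lambda)=\lim_{m\to\infty}\int d^nx\,\psi_m(x)D(\lambda;x),\quad\lambda>0.
\end{equation}
\end{theorem}
\begin{proof}
Denote the integral in \eqref{5.1} by $\xi_m(\lambda)$, and put $\xi_m(\lambda)=0$ for $\lambda\leq0$. By \eqref{3.1} and scaling, $H$ has no positive eigenvalues, so $\xi_m$ is continuous on $(0,\infty)$. We claim that
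\begin{equation}\label{5.2}
|\xi_{m+1}(k^2)-\xi_m(k^2)|\leq C\min\big\{(kL_m)^n,(kL_m)^{-1}\big\},\quad k>0.
\end{equation}
The first bound follows from \eqref{2.1}, and it implies the second one when $kL_m$ is bounded. If $kL_m$ is large, dilate by the factor $k$, which replaces $K$ by $kK$ and the energy by $1$. On the support of the dilated function $\psi_{m+1}-\psi_m$, the distance to $kK$ is comparable to $kL_m$ and exceeds the diameter of $kK$. This function is a sum of $O((kL_m)^n)$ bumps to which Theorem \ref{t4.4}\,$(i)$ applies with $\ell=n$. This proves \eqref{5.2}.

Thus $\xi_m$ converges locally uniformly on $(0,\infty)$, and boundedly on bounded sets. For $f\in C_0^\infty(\R)$, \eqref{2.2} and an integration by parts give
\[
\tr\big(\psi_m^{1/2}[f(H)-f(H_0)]\psi_m^{1/2}\big)=\int_{\R}d\lambda\,\xi_m(\lambda)f'(\lambda).
\]
Since $f(H)-f(H_0)$ is of trace class and $\psi_m^{1/2}\to I$ strongly, the limit of $\xi_m$ satisfies \eqref{1.1}.
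\end{proof}

\section{Analysis of the Spectral Function Near $\partial K$}\label{s6}

In this section we compare $H$ with the Dirichlet Laplacian $H_+$ in $\R_+^n=\{x=(x',x_n)\,|\,x_n>0\}$. By the method of images, the spectral function of $H_+$ at energy $1$ equals $c_n-w(x_n)$, where
\begin{equation}\label{6.1}
w(s)=(2\pi)^{-n}\int_{|\eta|\leq1}d^n\eta\,\cos(2s\eta_n).
\end{equation}
The function $w$ is bounded and Lipschitz continuous. We put $P_+=E_{H_+}(1)$.

\begin{lemma}\label{l6.1}
Assume Hypothesis \ref{h2.1}, $0\in\partial K$, $\varrho=\varrho(0)\geq2$, and $\nu(0)=e_n$. Let $T\geq1$, and let $g\in L^2(\R^n)$ be supported in $\{|x'|\leq1,\,0\leq x_n\leq4T\}$. Then
\begin{equation}\label{6.2}
|(g,[P-P_+]g)|\leq CT^3\varrho^{-1}(\ln\varrho)^2\|g\|^2.
\end{equation}
\end{lemma}
\begin{proof}
Note that $\R_+^n\subset\Omega$. For $v\in C_0^\infty(\Omega)$ one has
\begin{equation}\label{6.3}
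|v(x',0)|^2\leq\frac{|x'|^2}{\varrho}\int_{\R}dx_n\,\big[|v|^2+|\partial_nv|^2\big].
\end{equation}
Indeed, if $|x'|\leq\varrho$, then $(x',-|x'|^2/\varrho)\in K$, and one integrates $\partial_nv$ from this point. If $|x'|>\varrho$, then $|x'|^2/\varrho>1$ and \eqref{6.3} follows from the one-dimensional Sobolev inequality. By density, the trace $\gamma v$ on $\{x_n=0\}$ satisfies
\begin{equation}\label{6.4}
\big\||x'|^{-1}\gamma v\big\|_{L^2(\R^{n-1})}\leq\varrho^{-1/2}\|v\|_{W^{1,2}(\Omega)},\quad v\in W_0^{1,2}(\Omega).
\end{equation}

Let $\Gamma$ be the polygonal path through $-1$, $-1+i$, $1+i$, $1+i/\varrho$. For $z\in\Gamma$ put $y=\dist(z,[0,\infty))$, and define
\[
u_z=(H_+-z)^{-1}g,\quad\phi_z=\partial_nu_z(\,\cdot\,,0_+),\quad v_z=(H-z)^{-1}g-u_z\in W_0^{1,2}(\Omega).
\]
We define $u_{\ol z}$ and $\phi_{\ol z}$ in the same way. Green's formula in $\R_+^n$ gives
\begin{equation}\label{6.5}
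(\nabla v,\nabla v_z)-z(v,v_z)=(\gamma v,\phi_z)_{L^2(\R^{n-1})},\quad v\in W_0^{1,2}(\Omega).
\end{equation}
By \eqref{6.4}, it follows that $\|v_z\|_{W^{1,2}(\Omega)}\leq Cy^{-1}\varrho^{-1/2}\||x'|\phi_z\|$. Next, take $v=u_{\ol z}$ in \eqref{6.5}. The right-hand side vanishes, and by Green's formula the left-hand side equals $(g,v_z)-(\phi_{\ol z},\gamma v_z)$. A second use of \eqref{6.4} therefore yields
\begin{equation}\label{6.6}
|(g,v_z)|\leq C(y\varrho)^{-1}\big\||x'|\phi_z\big\|\,\big\||x'|\phi_{\ol z}\big\|.
\end{equation}

Taking the Fourier transform in $x'$, one has
\[
\widehat\phi_z(\eta')=\int_0^{4T}dx_n\,e^{i\kappa x_n}\widehat g(\eta',x_n),\quad\kappa=(z-|\eta'|^2)^{1/2},\;\Im(\kappa)>0.
\]
The function $|\nabla_{\eta'}\kappa|^2=|\eta'|^2/|z-|\eta'|^2|$ is bounded for $|\eta'|\geq2$, and its integral over $|\eta'|\leq2$ is at most $C\ln(2/y)$. Moreover, the support condition on $g$ implies
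\[
\|\nabla_{\eta'}\widehat g\|\leq\|g\|,\qquad\sup_{\eta'}\|\widehat g(\eta',\,\cdot\,)\|_{L^2(\R)}\leq C\|g\|.
\]
Differentiating in $\eta'$, one obtains $\||x'|\phi_z\|^2\leq CT^3\ln(2/y)\|g\|^2$, and the same bound holds for $\phi_{\ol z}$. Hence the integral of \eqref{6.6} along $\Gamma$ is bounded by the right-hand side of \eqref{6.2}.

It remains to apply Lemma \ref{lA.1}, with $y_0=1/\varrho$, to the spectral measures of $g$ with respect to $H$ and $H_+$. At $z=1+iy_0$, odd reflection and the bound \eqref{3.1} for $H_0$ give $|(g,u_z)|\leq CT\|g\|^2$. Together with \eqref{6.6}, this shows that both error terms are at most $CT^3\varrho^{-1}(\ln\varrho)\|g\|^2$.
\end{proof}

\begin{theorem}\label{t6.2}
Assume Hypothesis \ref{h2.1}. There exists $r_0=r_0(n,\eps)$ such that for $r\geq r_0$ and $T=r^\eps$,
\begin{equation}\label{6.7}
\int_{0<d(x)<2T}d^nx\,|D(x)-w(d(x))|\leq C|\partial K|r^{-1+7\eps}.
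\end{equation}
\end{theorem}
\begin{proof}
Let $0<d(x_0)<3T$, $B=B(x_0,1)$, and $\varrho=\varrho(p(x_0))$. We first show that
\begin{equation}\label{6.8}
\int_{B\cap\Omega}d^nx\,|D(x)-w(d(x))|\leq Cr^{5\eps}\beta(p(x_0)).
\end{equation}
Since the integrand is bounded, we may assume $\varrho\geq2$. Choose coordinates as in Lemma \ref{l6.1} with $p(x_0)=0$, so that $x_0=d(x_0)e_n$. The set $B\cap\Omega\cap\{x_n\leq0\}$ is contained in $\{|x'|\leq1,\,-1/\varrho\leq x_n\leq0\}$, and hence contributes $O(1/\varrho)$. On $B_+=B\cap\R_+^n$ one has $x_n\leq d(x)\leq x_n+1/\varrho$, so replacing $w(d(x))$ by $w(x_n)$ also costs $O(1/\varrho)$.

Put $X=1_{B_+}[P_+-P]1_{B_+}$. Its diagonal is $D(x)-w(x_n)$, $x\in B_+$. Lemma \ref{l6.1} bounds the norm of the self-adjoint operator $X$, and Lemma \ref{l2.2} gives $\|X\|_{\cB_\eps}\leq C$. Since $\varrho\leq r$,
\begin{align*}
\int_{B_+}d^nx\,|D(x)-w(x_n)|&\leq\|X\|_{\cB_1}\leq\|X\|^{1-\eps}\|X\|_{\cB_\eps}^\eps\\
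&\leq CT^3(\ln r)^2\varrho^{-1+\eps}\leq Cr^{5\eps}/\varrho.
\end{align*}
This proves \eqref{6.8}.

Every $x\in\Omega$ lies in a half-space contained in $\Omega$, so at least half of $B(x,1)$ belongs to $\Omega$. Integrating \eqref{6.8} with respect to $x_0$, and using \eqref{2.4} and \eqref{2.5}, one bounds the left-hand side of \eqref{6.7} by
\[
Cr^{5\eps}\int_{0<d(x_0)<3T}d^nx_0\,\beta(p(x_0))\leq Cr^{5\eps}|\partial K|\frac{T\ln r+T^2}{r}.\qedhere
\]
\end{proof}

The coefficient of the surface term comes from the following computation.

\begin{lemma}\label{l6.3}
Let $T\geq1$ and $\zeta\in C^\infty([0,\infty))$, with $\zeta=1$ on $[0,T/2]$, $\zeta=0$ on $[2T,\infty)$, and $|\zeta^{(j)}|\leq C_jT^{-(1-\eps)j}$, $j\geq0$. Then
\begin{equation}\label{6.9}
\int_0^\infty ds\,\zeta(s)w(s)=\tfrac14c_{n-1}+O(T^{-\infty}).
\end{equation}
\end{lemma}
\begin{proof}
One has $w(s)=\int_{-1}^1d\tau\,m(\tau)\cos(2s\tau)$ with $m(\tau)=(2\pi)^{-1}c_{n-1}(1-\tau^2)^{(n-1)/2}$. Write $m=m_1+m_2$, where $m_1\in C_0^\infty((-1,1))$ is even and $m_2$ vanishes on $[-1/2,1/2]$. The cosine transform of $m_1$ is a Schwartz function whose integral over $(0,\infty)$ equals $\pi m(0)/2=c_{n-1}/4$. Hence $m_1$ contributes $c_{n-1}/4+O(T^{-\infty})$. For $|\tau|\geq1/2$, repeated integration by parts produces no boundary terms and gives $\int_0^\infty ds\,\zeta(s)\cos(2s\tau)=O(T^{-\infty})$. This disposes of $m_2$.
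\end{proof}

\section{Weyl Asymptotics for $\xi(\,\cdot\,;H,H_0)$ and a P\'olya-Type Inequality}\label{s7}

We now combine Theorems \ref{t4.4}, \ref{t5.1}, and \ref{t6.2}.

\begin{proof}[Proof of Theorem \ref{t1.1}]
The value $\xi(k^2)$ for the obstacle $K$ equals the value $\xi(1)$ for the obstacle $kK$. Since $\eps$ may be taken arbitrarily small, it suffices to prove that for $r\geq1$,
\begin{equation}\label{7.1}
\big|\xi(1)-c_n|K|-\tfrac14c_{n-1}|\partial K|\big|\leq C|\partial K|r^{-1+(n+5)\eps}.
\end{equation}

\emph{A partition of unity.} Let $r_1=r_1(n,\eps)$ be sufficiently large, and put
\[
T=(\max\{r,r_1\})^\eps,\qquad\sigma(x)=(\max\{d(x),T\})^{1-\eps}.
\]
The function $\sigma(\,\cdot\,)$ has Lipschitz constant at most $T^{-\eps}$. By the standard construction for slowly varying metrics (cf.\ \cite[Sect.~1.4]{Ho90}), there are balls $B_j=B(x_j,\sigma_j)$, $\sigma_j=\sigma(x_j)$, with overlap bounded in terms of $n$, and functions $a_j\in C_0^\infty(B_j)$ such that
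\[
a_j\geq0,\quad\sum_ja_j=1,\quad|\partial^\alpha a_j|\leq C_\alpha\sigma_j^{-|\alpha|}.
\]
Let $\Psi$ be the sum of those $a_j$ with $d(x_j)<T$. Then $\Psi=1$ on $\{d\leq T/2\}$, $\Psi=0$ on $\{d\geq2T\}$, and $|\partial^\alpha\Psi|\leq C_\alpha T^{-(1-\eps)|\alpha|}$. Since $D=c_n$ on $K$, Theorem \ref{t5.1} yields
\begin{equation}\label{7.2}
\xi(1)=c_n|K|+\int_\Omega d^nx\,\Psi D+\lim_{m\to\infty}\sum_{d(x_j)\geq T}I_{j,m},\qquad I_{j,m}=\int d^nx\,a_j\psi_mD.
\end{equation}
Let $d(x_j)\geq T$ and $x_0\in B_j$. Then $d(x_j)/2\leq d(x_0)\leq2d(x_j)$. For large $m$, the function $a_j\psi_m$ is a bump at $x_0$, supported in $B(x_0,4\sigma(x_0))$, with constants independent of $j$, $m$, and $K$. All bounds on $I_{j,m}$ below are therefore uniform for large $m$.

\emph{Large distances.} By John's ellipsoid theorem, $K$ is contained in a rectangular box with half-sides $s_1\geq\dots\geq s_n\geq r\geq1$ such that $s_1\cdots s_{n-1}\leq C|\partial K|$. Let $t\geq T$, let $\ell$ be the number of indices $i$ with $s_i\leq t$, and put $\ell_*=\max\{\ell,1\}$. By the coarea formula and the monotonicity of surface area,
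\[
\sum_{t\leq d(x_j)<2t}\sigma_j^n\leq C|\{0<d<4t\}|\leq Ct\prod_{i=1}^{n-1}(s_i+t)\leq C|\partial K|t^{\ell_*}.
\]
Thus \eqref{4.10} implies
\[
\sum_{t\leq d(x_j)<2t}|I_{j,m}|\leq C|\partial K|t^{\ell_*}t^{(-1+2\eps)(1+\ell_*)}t^{-1+3\eps}\leq C|\partial K|t^{-2+(2n+5)\eps}.
\]
Summing over dyadic ranges gives
\begin{equation}\label{7.3}
\sum_{d(x_j)\geq t}|I_{j,m}|\leq C|\partial K|t^{-2+(2n+5)\eps},\quad t\geq T.
\end{equation}
If $1\leq r\leq r_1$, then $|\{0<d<2T\}|\leq C|\partial K|$, and \eqref{7.1} already follows from \eqref{2.1}, \eqref{7.2}, and \eqref{7.3} with $t=T$. From now on let $r\geq r_1$, so that $T=r^\eps$. Taking $t=r^{1/2}$ in \eqref{7.3}, one obtains
\begin{equation}\label{7.4}
\sum_{d(x_j)\geq r^{1/2}}|I_{j,m}|\leq C|\partial K|r^{-1+(n+3)\eps}.
\end{equation}

\emph{Intermediate distances.} Let $T\leq t\leq r^{1/2}$ and $t\leq d(x_j)<2t$. Every $x_0\in B_j$ satisfies $2d(x_0)\geq r^\eps$, so \eqref{4.11} applies at $x_0$. We average that estimate over $x_0\in B_j$ and sum over $j$:
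\[
\sum_{t\leq d(x_j)<2t}|I_{j,m}|\leq Ct^{-1+7\eps}\int_{0<d(x)<4t}d^nx\,\min\big\{\beta(p(x)),t^{-2}\big\}.
\]
By \eqref{2.5} with $F=\min\{t^2\beta\circ p,1\}$, and by \eqref{2.4}, the last integral is at most
\[
4t\int_{\partial K}dS\,\beta+C|\partial K|r^{-1}\leq Ct|\partial K|r^{-1}\ln r.
\]
Summing over dyadic $t$ yields
\begin{equation}\label{7.5}
\sum_{T\leq d(x_j)<r^{1/2}}|I_{j,m}|\leq C|\partial K|r^{-1+4\eps}.
\end{equation}

\emph{The boundary layer.} By Theorem \ref{t6.2} and \eqref{2.5},
\[
\int_\Omega d^nx\,\Psi D=\int_{\partial K}dS(q)\int_0^{2T}ds\,\Psi(q+s\nu(q))w(s)+O\big(|\partial K|r^{-1+7\eps}\big).
\]
The function $s\mapsto\Psi(q+s\nu(q))$ satisfies the assumptions of Lemma \ref{l6.3}, uniformly in $q$. Therefore,
\begin{equation}\label{7.6}
\int_\Omega d^nx\,\Psi D=\tfrac14c_{n-1}|\partial K|+O\big(|\partial K|r^{-1+7\eps}\big).
\end{equation}
Inserting \eqref{7.4}--\eqref{7.6} in \eqref{7.2} proves \eqref{7.1}.
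\end{proof}

Since the constant in \eqref{1.4} does not depend on $K$, one obtains an exterior analog of P\'olya's inequality above a universal threshold.

\begin{corollary}\label{c7.1}
There exists $\Lambda_n\in(0,\infty)$ such that for every convex body $K\subset\R^n$ with inradius $r$,
\begin{equation}\label{7.7}
\xi(k^2;H,H_0)\geq c_n|K|k^n+\tfrac18c_{n-1}|\partial K|k^{n-1},\quad k\geq\Lambda_n/r.
\end{equation}
\end{corollary}
\begin{proof}
Take $\eps=1/2$ in \eqref{1.4}, and choose $\Lambda_n\geq1$ with $C_{n,1/2}\Lambda_n^{-1/2}\leq c_{n-1}/8$.
\end{proof}

\begin{remark}\label{r7.2}
We have not decided whether \eqref{1.4} holds with $\eps=0$, nor whether $\xi(k^2)\geq c_n|K|k^n$ for all $k>0$. The Dirichlet condition is used essentially in Section \ref{s3} and in \eqref{6.3}, and no assertion is made about other boundary conditions. \hfill$\diamond$
\end{remark}

\appendix

\section{Pleijel's Inversion Formula}\label{sA}

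In this appendix we recall the formula of Pleijel \cite{Pl63} in the two forms used above.

\begin{lemma}\label{lA.1}
Let $\mu$ be a finite positive measure on $[0,\infty)$, let $F(z)=\int d\mu(\lambda)\,(\lambda-z)^{-1}$, and let $y_0>0$. Let $\Gamma$ be a path from $-1$ to $1+iy_0$ which, apart from its initial point, lies in the open upper half-plane. Then
\begin{equation}\label{A.1}
J:=\frac1\pi\Im\int_\Gamma dz\,F(z)=\frac12\mu([0,\infty))-\frac1\pi\int_{y_0}^\infty dy\,\Re F(1+iy),
\end{equation}
and, with an absolute constant $C$,
\begin{equation}\label{A.2}
|\mu([0,1])-J|\leq Cy_0|F(1+iy_0)|.
\end{equation}
\end{lemma}
\begin{proof}
Put $\tau=(\lambda-1)/y_0$. By Fubini's theorem, both expressions in \eqref{A.1} equal $\int d\mu(\lambda)\,[\frac12-\frac1\pi\arctan\tau]$. The elementary inequality
\[
\bigg|1_{(-\infty,0]}(\tau)-\frac12+\frac1\pi\arctan\tau+\frac1\pi\frac{\tau}{1+\tau^2}\bigg|\leq\frac{C}{1+\tau^2}
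\]
and the identity $y_0F(1+iy_0)=\int d\mu(\lambda)\,(\tau+i)/(1+\tau^2)$ then give \eqref{A.2}.
\end{proof}

\section{Notational Conventions}\label{sB}

The open ball with center $x$ and radius $s$ is denoted by $B(x,s)$, and $1_E$ is the indicator function of a set $E$. The symbol $|E|$ denotes volume or, for subsets of a convex hypersurface, surface area; $dS$ is the surface measure. The inradius of $K$ is the largest radius of a ball contained in $K$.

Scalar products $(\,\cdot\,,\,\cdot\,)$ are taken in $L^2$ and are linear in the second argument. An unmarked norm is the $L^2$-norm of a function or the operator norm of an operator. The Schatten classes are denoted by $\cB_s$, $s>0$, and $\|\cdot\|_{\cB_s}$ is the $\ell^s$ (quasi-)norm of the singular values.

The letters $C$ and $c$ denote positive constants which may change from line to line. They may depend on $n$, on $\eps$, on displayed subscripts, and on the constants in the derivative bounds of cutoff functions, but never on $K$. The symbol $O(t^{-\infty})$ stands for a quantity bounded by $C_Nt^{-N}$ for every $N\in\N$.

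\end{document}
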